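\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cLb}{\overline{\mathcal{L}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\qb}[2]{\binom{#1}{#2}_{\!q}}

\begin{document}

\title[Every Variety Appears]{Every Variety Appears in the Count of Subrings of $\Z^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

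\begin{abstract}
Let $f_n(k)$ be the number of subrings of $\Z^n$ of index $k$. We prove that the number of $\F_p$-points of any scheme of finite type over $\Z$ is, up to an error smaller than any prescribed power of $p$, a fixed linear combination of the numbers $f_n(p^e)$ whose coefficients are rational functions of $p$. It follows that the cohomology of any smooth projective variety over $\Q$ appears in the subring zeta function of $\Z^n$ for all large $n$. This answers questions of Atanasov, Kaplan, Krakoff, and Menzel, and of Ray.
\end{abstract}

\subjclass[2020]{Primary 11M41; Secondary 11G25, 05B35, 20E07}
\keywords{Subrings, Zeta functions of groups and rings, Point counts, Universality}

\maketitle

\section{Introduction}\label{sec1}

This paper determines how complicated the number of subrings of $\Z^n$ of index $p^e$ can be as a function of the prime $p$. For comparison, we first recall the situation for subgroups.

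\subsection{Counting Subgroups of $\Z^n$}

Listing Hermite normal forms shows that $\Z^n$ has exactly $\binom{n-1+e}{e}_p$ subgroups of index $p^e$. This Gaussian binomial coefficient is a polynomial in $p$. Equivalently, each Euler factor of the subgroup zeta function $\zeta(s)\zeta(s-1)\cdots\zeta(s-n+1)$ is the same rational function of $p$ and $p^{-s}$; see \cite{GSS}. So the subgroup counts carry no arithmetic information about $p$ other than its size.

\subsection{Counting Subrings of $\Z^n$}

Give $\Z^n$ the componentwise product. Subrings are required to contain $(1,\ldots,1)$. Write $f_n(k)$ for the number of subrings of index $k$, and put
\[
\zeta^R_{\Z^n,p}(s)=\sum_{e\ge0}f_n(p^e)p^{-es}.
\]
This series is also the local factor, at any completely split prime, of the zeta function that counts orders in a number field of degree $n$ \cite{KMTB}. The following is \cite[Question 1.1]{AKKM}.

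\begin{question}\label{q1}
What kind of function of $p$ is $f_n(p^e)$ when $n$ and $e$ are held fixed?
\end{question}

It is a polynomial when $e$ is small. This was shown by Liu for $e\le5$ \cite{Liu}, by Atanasov, Kaplan, Krakoff, and Menzel for $e\le8$ \cite{AKKM}, and by Mishra and Ray for $e=9$ \cite{MishraRay}; see also \cite{BPS,Isham}. Voll asked whether $\zeta^R_{\Z^n,p}(s)$ is always one rational function of $p$ and $p^{-s}$ \cite[Question 3.7]{VollRecent}. Ray recently gave a negative answer.

\begin{thm}\cite[Theorem 1.2]{Ray}
No polynomial in $p$ agrees with $f_{10}(p^{17})$ for all large primes $p$.
\end{thm}

Ray's proof locates the cusp form of weight $12$ and level $1$ in this count. He asks which other modular forms occur, and whether modular forms are enough to describe all of the $f_n(p^e)$ \cite[Section 1.5]{Ray}. Our main theorem says that, taken together, these functions are as complicated as point counts of arbitrary systems of polynomial equations.

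\begin{thm}\label{main}
Let $X$ be a scheme of finite type over $\Z$ and let $M$ be a positive integer. There are finitely many pairs $(n_i,e_i)$ and rational functions $r_i$ with coefficients in $\Q$ such that
\[
\#X(\F_p)=\sum_i r_i(p)\,f_{n_i}(p^{e_i})+O(p^{-M})
\]
as $p\to\infty$.
\end{thm}

In particular, for all large $p$ we can recover $\#X(\F_p)$ exactly, by rounding one fixed linear combination of subring counts to the nearest integer.

\subsection{Motivation: Varieties in Subring Zeta Functions}

Let $L$ be $\Z^n$ or the ring of integers $\OK$ of a number field. Work of du Sautoy and Grunewald \cite{dSG}, in the form given in \cite[Theorem A]{Voll} and \cite[Theorem 5.1]{AKKM}, provides smooth projective varieties $V_t$ over $\Q$ and rational functions $W_t$ such that
\begin{equation}\label{formula}
\zeta^R_{L,p}(s)=\sum_{t=1}^m\#V_t(\F_p)\,W_t(p,p^{-s})
\end{equation}
for almost all $p$. We call any such identity a \emph{formula for $L$}. Varieties need not be geometrically connected. The next question is raised in \cite[Section 5.1]{AKKM}.

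\begin{question}\label{q2}
Which varieties are needed in a formula for $\Z^n$?
\end{question}

The $V_t$ are not unique, so we phrase the answer in terms of their cohomology. Fix a prime $\ell$. An irreducible Galois representation \emph{appears} in a smooth projective variety $V$ over $\Q$ if one of its Tate twists is a composition factor of $H^*(V_{\overline\Q},\overline\Q_\ell)$.

\begin{thm}\label{galois}
Let $X$ be a smooth projective variety over $\Q$. There is an $n_0$ such that the following hold for all $n\ge n_0$.
\begin{enumerate}
\item Given any formula for $\Z^n$, every irreducible representation of $\mathrm{Gal}(\overline\Q/\Q)$ that appears in $X$ appears in one of the $V_t$.
\item Given any number field $K$ of degree $n$ and any formula for $\OK$, the same is true of representations of $\mathrm{Gal}(\overline\Q/F)$, for a suitable number field $F$.
\end{enumerate}
\end{thm}

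So the answer to Question \ref{q2} is that all varieties are needed. Particular choices of $X$ answer Ray's questions.

\begin{cor}\label{cor}
\begin{enumerate}
\item Let $\rho$ be an irreducible Artin representation, or the representation attached to a holomorphic newform of any weight and level. For all large $n$, every formula for $\Z^n$ involves a variety in which $\rho$ appears.
\item Some $f_n(p^e)$ is not given, for almost all $p$, by any polynomial in $p$ and the $p$th coefficients of finitely many newforms.
\item Fix an integer $d$ and a prime $p_0$. For all large $n$, every formula for $\Z^n$ involves a variety of dimension at least $d$ and a variety with bad reduction at $p_0$.
\end{enumerate}
\end{cor}

The model for Theorem \ref{main} is the theorem of Belkale and Brosnan that point counts of graph hypersurfaces generate all point counts \cite{BB}. Like their proof, and like Vakil's proof of Murphy's law for moduli spaces \cite{Vakil}, ours ends with the construction of von Staudt that underlies Mn\"ev's universality theorem \cite{Mnev}. In those settings one designs a graph or a geometric object to suit $X$. Similarly, du Sautoy designed a nilpotent group to suit an elliptic curve \cite{dS}. Here we may only choose two integers. Each $f_n(p^e)$ adds together subrings of every shape, and the difficulty is to prove that the contribution of a given variety is not cancelled by the rest.

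\subsection{Outline of the Paper}

The proof is a chain of interpolation arguments, each of which separates a counting function into finer ones. In Section \ref{sec2} we separate subrings by their number of generators. This gives access to the probability that random points of affine space have the generic Hilbert function. In Section \ref{sec3} we extract from that probability the moments of the number of points on a hypersurface. High moments detect hyperplane arrangements with a given characteristic polynomial, and these lead to arbitrary point configurations and to Theorem \ref{main}. Section \ref{sec4} contains the proofs of Theorem \ref{galois} and Corollary \ref{cor}. Some open problems are collected in Section \ref{sec5}.

\section{Irreducible Subrings and Their Generators}\label{sec2}

\subsection{The Span of the Subring Counts}

Let $\oo$ be a compact discrete valuation ring with uniformizer $\pi$ and residue field $\F_q$. A \emph{subring} of $\oo^n$ is a unital $\oo$-subalgebra of finite index. We write $f_n(q^e)$ for the number of index $q^e$, and regard it as a function of $\oo$. For $\oo=\Z_p$ this is the number defined in Section \ref{sec1}. Let $[n]=\{1,\ldots,n\}$.

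We identify two real-valued functions of $\oo$ if they agree whenever $q$ is large. Such functions form a vector space over $\Q(q)$. In every estimate the discrete parameters are fixed first and then $q\to\infty$. Implied constants may depend on all of these parameters, but not on $\oo$.

\begin{definition}
Let $\cL$ be the $\Q(q)$-span of the functions $f_n(q^e)$. Let $\cLb$ be the space of functions that lie within $O(q^{-M})$ of an element of $\cL$ for every $M$.
\end{definition}

Both spaces contain $\Q(q)$, since $f_1(1)=1$. A function that lies within $O(q^{-M})$ of $\cLb$ for every $M$ belongs to $\cLb$. Theorem \ref{main} is the case $\oo=\Z_p$ of the following result.

\begin{thm}\label{general}
For every scheme $X$ of finite type over $\Z$, we have $\#X(\F_q)\in\cLb$.
\end{thm}

The invertibility of confluent Vandermonde matrices over $\Q(q)$ gives our basic tool.

\begin{lemma}\label{vandermonde}
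Let $\lambda_1,\ldots,\lambda_r\in\Q(q)$ be distinct and nonzero, and let $c_{i,s}$ be finitely many functions of $\oo$. If $\sum_{i,s}c_{i,s}\binom ns\lambda_i^n\in\cL$ for every $n\ge1$, then each $c_{i,s}\in\cL$.
\end{lemma}

\subsection{Subrings of Fixed Excess}

Following Liu, we call a subring \emph{irreducible} if the coordinates of each of its elements are congruent modulo $\pi$, or equivalently if it is a local ring. Let $g_n(q^e)$ count the irreducible subrings of index $q^e$. Since $\oo$ is complete, every subring is uniquely a product of irreducible subrings on the blocks of a partition of $[n]$; compare \cite[Theorem 3.4]{Liu}.

Let $R\subseteq\oo^n$ be irreducible, with maximal ideal $\mm=R\cap\pi\oo^n$. Its \emph{excess} $k$ is the length of $\pi\oo^n/\mm$, so that its index is $q^{n-1+k}$. Put
\[
d(R)=\dim_{\F_q}\mm/(\mm^2+\pi\oo)\le n-1.
\]
By Nakayama's lemma, elements of $\mm$ generate $R$ as an $\oo$-algebra exactly when they span this quotient. Let $G(n,k,d)$ be the number of irreducible $R\subseteq\oo^n$ with excess $k$ and $d(R)=d$.

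\begin{prop}\label{propG}
We have $G(n,k,d)\in\cL$ for all $n,k,d$.
\end{prop}

We prove this by studying how the number of subrings of a fixed excess varies with $n$. Let $\epsilon_1,\ldots,\epsilon_n$ be the standard basis of $\oo^n$. Call $i\in[n]$ \emph{exceptional} for $R$ if $\pi^2\epsilon_i\notin R$.

\begin{lemma}\label{exceptional}
An irreducible subring of excess $k$ has at most $2k$ exceptional indices.
\end{lemma}

\begin{proof}
Let $\Lambda=\pi^{-1}\mm$, so that $\oo^n/\Lambda$ has length $k$. Choose $A\subseteq[n]$ of size at most $k$ such that the $\epsilon_a$ with $a\in A$ generate $\oo^n/\Lambda$. Choose $B\subseteq[n]\setminus A$ of size at most $k$ such that the $\epsilon_b$ with $b\in B$ generate the same submodule of $\oo^n/\Lambda$ as all of the $\epsilon_b$ with $b\notin A$. If $i\notin A\cup B$, then $\Lambda$ contains vectors $u=\epsilon_i+u'$ and $v=\epsilon_i+v'$ with $u'$ supported on $A$ and $v'$ supported on $B$. Thus $\pi^2\epsilon_i=(\pi u)(\pi v)\in R$.
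\end{proof}

For fixed $s$ and $i$, the Gaussian coefficient $\qb{n-s}{i}$ is a polynomial of degree $i$ in $q^n$, for all $n\ge s$. So we can define polynomials $N_{s,k}$ of degree at most $k$ by $N_{0,k}(q^n)=\qb{n-1}{k}$ and
\begin{equation}\label{Nsk}
N_{s,k}(q^n)=\sum_{i=0}^k\qb{n-s}{i}\sum_{d=0}^{s-1}q^{id}\,G(s,k-i,d)\qquad(s\ge1).
\end{equation}

\begin{lemma}\label{gluing}
Let $n\ge1$ and let $J\subseteq[n]$ have size $s$. The number of irreducible subrings of $\oo^n$ of excess $k$ with no exceptional index outside $J$ is $N_{s,k}(q^n)$.
\end{lemma}

\begin{proof}
If $s=0$, then $\mm/\pi^2\oo^n$ may be any subspace of codimension $k$ in $\pi\oo^n/\pi^2\oo^n$ that contains the class of $(\pi,\ldots,\pi)$.

Suppose that $s\ge1$. Fix the projection $R_0$ of $R$ to $\oo^J$, let $\mm_0$ be its maximal ideal, and put $Y=\pi\oo^{n-s}/\pi^2\oo^{n-s}$. Consider submodules $\mm\subseteq\mm_0\oplus\pi\oo^{n-s}$ that contain $0\oplus\pi^2\oo^{n-s}$ and project onto $\mm_0$. They correspond to pairs consisting of a subspace $Y'\subseteq Y$ and an $\oo$-linear map $\lambda\colon\mm_0\to Y/Y'$.

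Such an $\mm$ is the maximal ideal of an irreducible subring if and only if it contains $(\pi,\ldots,\pi)$ and is closed under multiplication. These conditions say that $\lambda(\pi)$ is the class of $(\pi,\ldots,\pi)$ and that $\lambda(\mm_0^2)=0$. Since $\pi\notin\mm_0^2$, there are $q^{i\,d(R_0)}$ such maps, where $i=\dim Y/Y'$. The excess of $R$ is $i$ more than that of $R_0$. Summing over $i$, $Y'$, and $R_0$ gives \eqref{Nsk}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propG}]
Put $\Delta_{s,k}=\sum_{a=0}^s(-1)^{s-a}\binom saN_{a,k}$. By inclusion--exclusion, $\Delta_{s,k}(q^n)$ counts the subrings whose set of exceptional indices equals a given set of size $s$. By Lemma \ref{exceptional}, $\Delta_{s,k}$ is the zero polynomial when $s>2k$. Therefore
\begin{equation}\label{gn}
g_n(q^{n-1+k})=\sum_{s=0}^{2k}\binom ns\Delta_{s,k}(q^n)\qquad(n\ge1).
\end{equation}
The explicit formulas for $k\le4$ in \cite{BPS} have this shape.

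We claim that the coefficients of every $\Delta_{s,k}$ lie in $\cL$. If $k\le1$, no index is exceptional and $g_n(q^{n-1+k})=\qb{n-1}{k}$, so the claim follows from Lemma \ref{vandermonde}. In general, \eqref{gn} gives
\[
\Gamma_k(w):=\sum_{n\ge1}g_n(q^{n-1+k})\frac{w^n}{n!}=E_k(w)-N_{0,k}(1),
\]
where $E_k(w)$ is a linear combination of the functions $w^s\exp(q^aw)$ with $s\le2k$ and $a\le k$. Up to nonzero factors in $\Q(q)$, its coefficients are those of the $\Delta_{s,k}$. Note that $N_{0,k}(1)\in\Q(q)$.

The decomposition into irreducible subrings gives
\[
\sum_{n,e\ge0}f_n(q^e)\frac{w^n}{n!}y^{e-n}=\exp\Big(\sum_{k\ge0}\Gamma_k(w)y^{k-1}\Big).
\]
Multiply both sides by
\[
\exp\Big(-\Gamma_0(w)y^{-1}-\Gamma_1(w)+\sum_{k\ge2}N_{0,k}(1)y^{k-1}\Big)\in\Q(q)((y))[[w]].
\]
We find that all coefficients of $\exp\big(\sum_{k\ge2}E_k(w)y^{k-1}\big)$ lie in $\cL$. The coefficient of $y^{k-1}$ in this series is $E_k(w)$ plus a finite linear combination of products of two or more of the $E_{k'}(w)$. These products involve only exponentials $\exp(\lambda w)$ in which $\lambda$ is a sum of at least two powers of $q$. As elements of $\Q(q)$, such $\lambda$ differ from every $q^a$. Lemma \ref{vandermonde}, applied to the coefficients of $w^n/n!$, proves the claim.

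It follows that the coefficients of every $N_{s,k}$ lie in $\cL$. The polynomials $\qb{n-s}{i}$ in \eqref{Nsk} have distinct degrees, and $k$ is arbitrary. So $\sum_dq^{id}G(s,k,d)\in\cL$ for all $i$ and $k$. One more application of Lemma \ref{vandermonde} finishes the proof.
\end{proof}

\subsection{Subrings Generated by Random Elements}

Let $\cP_j$ be the space of polynomials over $\F_q$ of degree at most $j$ in $d$ variables, and let $h_j=\binom{d+j}{j}$ be its dimension. Points $x_1,\ldots,x_n\in\F_q^d$ are \emph{$j$-independent} if the evaluation map $\cP_j\to\F_q^n$ is surjective. From now on the $x_i$ are chosen independently and uniformly at random.

\begin{definition}
Let $U_j(n,d)$ be the probability that $x_1,\ldots,x_n$ are $j$-independent. For $h_{j-1}\le n\le h_j$, let $T_j(n,d)$ be the probability that they are $j$-independent and that no nonzero element of $\cP_{j-1}$ vanishes at all of them.
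\end{definition}

\begin{prop}\label{propT}
We have $T_j(n,d)\in\cL$.
\end{prop}

\begin{proof}
Choose a Haar-random $n\times d$ matrix over $\oo$. Its rows $\tilde x_1,\ldots,\tilde x_n$ reduce to random points $x_1,\ldots,x_n$. Let $R$ be the $\oo$-algebra generated by $\pi$ times its columns. As a module, $R$ is spanned by the vectors $\pi^{|\alpha|}(\tilde x_1^\alpha,\ldots,\tilde x_n^\alpha)$, where $\alpha$ runs over exponents of monomials. So the length of $\oo^n/R$ is
\[
\min_B\Big(\sum_{\alpha\in B}|\alpha|+\operatorname{ord}_\pi\det(\tilde x_i^\alpha)_{i\in[n],\,\alpha\in B}\Big),
\]
where $B$ runs over sets of $n$ exponents.

Let $n-1+k$ be the smallest value of $\sum_{\alpha\in B}|\alpha|$. It is attained when $B$ contains all exponents of degree less than $j$ and none of degree greater than $j$. One of these sets has a unit determinant exactly when $\cP_{j-1}\to\F_q^n$ is injective and $\cP_j\to\F_q^n$ is surjective. Thus $T_j(n,d)$ is the probability that $R$ has excess $k$.

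The $d$ generators are uniform in $\pi\oo^n$. They lie in the maximal ideal of a given irreducible subring of excess $k$ with probability $q^{-dk}$. They then generate it if they span $\mm/(\mm^2+\pi\oo)$. Hence
\[
T_j(n,d)=q^{-dk}\sum_{d'=0}^{n-1}G(n,k,d')\prod_{i=0}^{d'-1}(1-q^{i-d}),
\]
and Proposition \ref{propG} applies.
\end{proof}

\section{Recovering Point Counts}\label{sec3}

\subsection{Statement of Results}

We pass from Proposition \ref{propT} to Theorem \ref{general} in three steps. Their proofs are deferred to Sections \ref{secU}, \ref{secA}, and \ref{secR}.

\begin{prop}\label{propU}
We have $U_j(n,d)\in\cLb$ for all $j\ge3$ and all $n,d\ge1$.
\end{prop}

For a finite set $Z$ of points in a projective space, put
\[
\chi_Z(t)=\sum_{B\subseteq Z}(-1)^{|B|}t^{\operatorname{rk}B},
\]
where $\operatorname{rk}B$ is the dimension of the linear span of $B$. This is the characteristic polynomial of $Z$ with its coefficients reversed. Its degree is $\operatorname{rk}Z$. For points defined over $\F_q$, the value $\chi_Z(1/q)$ is the probability that a random linear form vanishes at no point of $Z$ \cite{CrapoRota}.

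\begin{prop}\label{propA}
For all $m$, $d$, and $\chi\in\Z[t]$, the number $A_{m,\chi}(d)$ of $m$-element sets $Z\subseteq\PP^d(\F_q)$ with $\chi_Z=\chi$ lies in $\cLb$.
\end{prop}

\begin{prop}\label{propR}
Let $\mathcal C$ be a collection of $3$-element subsets of $[r]$ that omits at least one such subset. The number of $r$-tuples of distinct points of $\PP^2(\F_q)$ whose collinear triples are exactly those in $\mathcal C$ lies in $\cLb$.
\end{prop}

\subsection{Proof of Theorem \ref{general}}

This step is von Staudt's construction, used as in \cite{BB,Mnev}. By stratifying $X$, we may assume that it is defined in $\mathbb A^k$ by equations $F_i=G_i$, where $F_i$ and $G_i$ have non-negative integer coefficients.

Choose four points of $\PP^2(\F_q)$ with no three collinear. Take coordinates in which they are $(0,0)$, $(1,1)$, and the horizontal and vertical points at infinity. Represent $a\in\F_q$ by the point $(a,a)$, and choose $k$ such points. Given $(a,a)$ and $(b,b)$, we can construct:
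\begin{enumerate}
\item the points $(0,b)$ and $(1,b)$, by intersecting horizontal and vertical lines;
\item the point $(a,ab)$, by intersecting the vertical line through $(a,a)$ with the line through $(0,0)$ and $(1,b)$;
\item the point $(a,a+b)$, by intersecting that vertical line with the line through $(0,b)$ and the point at infinity on the diagonal;
\item the points $(ab,ab)$ and $(a+b,a+b)$, by intersecting horizontal lines with the diagonal.
\end{enumerate}
Each new point is the intersection of two distinct lines, each of which joins two distinct earlier points. Construct the values of all $F_i$ and $G_i$ in this way, and require the points representing $F_i$ and $G_i$ to coincide.

The resulting set of tuples has $\#\mathrm{PGL}_3(\F_q)\cdot\#X(\F_q)$ elements. Membership in it depends only on which pairs of points coincide and which triples are collinear. After deleting repeated points, its size is therefore a fixed finite sum of the counts in Proposition \ref{propR}. \qed

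\subsection{Independent Points: Details}\label{secU}

Fix $j$. For $J\subseteq[n]$, let $\iota(J)$ be $1$ if the points $x_i$ with $i\in J$ are $j$-independent, and $0$ otherwise. Put
\[
\phi_s=\sum_{J\subseteq[s]}(-1)^{s-|J|}\iota(J).
\]
Then $\phi_0=1$ and $|\phi_s|\le2^s$. By inclusion--exclusion, any symmetric function $F$ of $x_1,\ldots,x_n$ satisfies
\begin{equation}\label{incl}
\E\big[\iota([n])F\big]=\sum_{s=0}^n\binom ns\E[\phi_sF].
\end{equation}
The terms of this expansion decay quickly when $d$ is large.

\begin{lemma}\label{decay}
Let $j\ge2$ and $C\ge1$. There is a constant $c=c(j,C)>0$ such that, for all $d$ sufficiently large in terms of $j$ and $C$,
\[
\Pr(\phi_s\ne0)=O(q^{-cds})\qquad(1\le s\le Cd^{j-1}).
\]
\end{lemma}

\begin{proof}
Let $a=\lfloor d/j\rfloor$. We first show that if $Y\subseteq(\F_q^a)^{\otimes m}$ is a subspace of dimension less than $(a/2)^m$, then independent uniform vectors $y_1,\ldots,y_m$ satisfy
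\begin{equation}\label{tensor}
\Pr(y_1\otimes\cdots\otimes y_m\in Y)\le mq^{-a/2}.
\end{equation}
This is trivial for $m=0$. For $m\ge1$, call $y$ bad if $Y_y=\{z:y\otimes z\in Y\}$ has dimension at least $(a/2)^{m-1}$. The spaces $y\otimes Y_y$ for linearly independent $y$ form a direct sum inside $Y$. So the bad vectors span a space of dimension less than $a/2$, and $y_1$ is bad with probability at most $q^{-a/2}$. If it is not bad, we apply induction to $Y_{y_1}$.

A \emph{relation} is a vector $b\in\F_q^s$ with $\sum_ib_if(x_i)=0$ for all $f\in\cP_j$. If some coordinate $i$ vanishes on every relation, then adding $i$ to $J$ does not change $\iota(J)$, and so $\phi_s=0$. Thus, for $q>s$, the event $\phi_s\ne0$ implies that there is a relation with no zero coordinate.

Select $j$ disjoint blocks of $a$ coordinates in $\F_q^d$. Let $z_i$ be the tensor product of the first $j-1$ blocks of $x_i$, and let $y_i$ be the last block. A relation satisfies $\sum_ib_i\,z_i\otimes y_i=0$. Given the $z_i$ and a vector $b$ with no zero coordinate, this happens with probability $q^{-a\operatorname{rk}(z_1,\ldots,z_s)}$.

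Let $\sigma=\min\big(s,\lfloor(a/2)^{j-1}\rfloor\big)$. Revealing the $z_i$ one at a time and using \eqref{tensor}, we see that $z_1,\ldots,z_\sigma$ have rank $r$ with probability $O(q^{-(\sigma-r)a/2})$. Summing over $b$ and $r$ gives
\[
\Pr(\phi_s\ne0)\ll\sum_{r=0}^\sigma q^{s}\,q^{-(\sigma-r)a/2}\,q^{-ar}\ll q^{s-a\sigma/2}.
\]
For large $d$, both $\sigma/s$ and $a/d$ are bounded below by positive constants depending only on $j$ and $C$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propU}]
Let $c=c(j,3)$, and fix $s_0\ge n$ with $cs_0\ge n+1$. We first take $d$ to be large. Let $N$ satisfy $2h_{j-1}\le N\le2h_{j-1}+s_0$. Then $N\le\min(h_j,3d^{j-1})$. A nonzero element of $\cP_{j-1}$ vanishes at a random point with probability at most $j/q$, so
\[
0\le U_j(N,d)-T_j(N,d)\le q^{h_{j-1}}(j/q)^N=O(q^{-h_{j-1}}).
\]
Since $j\ge3$, we have $h_{j-1}\ge d^2/2\ge cds_0$. By \eqref{incl} and Lemma \ref{decay},
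\[
T_j(N,d)=\sum_{s=0}^{s_0}\binom Ns\E[\phi_s]+O(q^{-cds_0}).
\]
The sum is a polynomial in $N$ of degree at most $s_0$, and its value at $N=n$ is $U_j(n,d)$. Interpolating from our $s_0+1$ values of $N$ and using Proposition \ref{propT}, we find that $U_j(n,d)$ is within $O(q^{-(n+1)d})$ of $\cL$ for all large $d$.

Next we interpolate in $d$. Whether the points are $j$-independent depends only on the column span of the $n\times d$ matrix with rows $x_i$. This span equals a given $r$-dimensional subspace with probability $q^{-dn}\prod_{i<r}(q^d-q^i)$. So $U_j(n,d)$ is a polynomial in $q^{-d}$ of degree at most $n$, with coefficients independent of $d$.

Now let $d$ be arbitrary and let $d_1$ be large. Lagrange interpolation writes $U_j(n,d)$ as a combination of $U_j(n,d_1),\ldots,U_j(n,d_1+n)$, with coefficients in $\Q(q)$ of size $O(q^{n(d_1+n)})$. Hence $U_j(n,d)$ is within $O(q^{n^2-d_1})$ of $\cL$. Letting $d_1\to\infty$ completes the proof.
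\end{proof}

\subsection{Hyperplane Arrangements: Details}\label{secA}

The difference $U_{D+1}-T_{D+1}$ is essentially the probability that $n$ random points lie on a hypersurface of degree $D$. It therefore resembles the $n$th moment of the number of points on such a hypersurface. We use these moments to average a polynomial that is very small except at the point count we want to detect.

\begin{proof}[Proof of Proposition \ref{propA}]
The cases $m\le2$ are elementary, so let $m=D+1$ with $D\ge2$. We may assume that $\chi=\chi_Z$ for some $m$-element set $Z$ over some finite field. There are finitely many such polynomials. Let $\kappa$ be their number, which depends only on $D$. If $r=\deg\chi$, then $r\ge2$ and
\begin{equation}\label{span}
A_{m,\chi}(d)=\qb{d+1}{r}A_{m,\chi}(r-1).
\end{equation}
So it suffices to treat $A_{m,\chi}(r-1)$. We take $d$ large in terms of $D$, and we write $h=h_D$ and $j=D+1$.

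\medskip
\noindent\textbf{Step 1: Spaces of polynomials.}
For a nonzero subspace $I\subseteq\cP_D$, let $\nu(I)q^{d-1}$ be the number of common zeros of $I$ in $\F_q^d$. Then $0\le\nu(I)\le D$. Call $I$ \emph{split} if it is spanned by a product of $D$ pairwise non-proportional polynomials of degree $1$.

By the Lang--Weil estimate \cite{LangWeil}, $\nu(I)=N+O(q^{-1/2})$ uniformly in $I$. Here $N$ is the number of distinct absolutely irreducible factors over $\F_q$ of the greatest common divisor of $I$. We have $N=D$ only when $I$ is split. Put $\Pi(z)=z(z-1)\cdots(z-D+1)$. Then
\begin{equation}\label{small}
\Pi(\nu(I))=O(q^{-1/2})\qquad\text{if $I$ is not split.}
\end{equation}

A split space spanned by $l_1\cdots l_D$ corresponds to the set $Z=\{[1],[l_1],\ldots,[l_D]\}$ in $\PP(\cP_1)=\PP^d$. We have $\chi_Z(1/q)=(1-1/q)(1-\nu(I)/q)$. So $\nu(I)$ is the value of a polynomial in $1/q$ that has constant term $D$ and degree less than $D$, and this polynomial determines and is determined by $\chi_Z$. Let $\mathcal N$ be the set of these $\kappa$ polynomials, and let $\nu_0\in\mathcal N$ correspond to $\chi$. Distinct elements of $\mathcal N$ differ by $\gg q^{-D}$. By \eqref{span} and the transitivity of $\mathrm{PGL}_{d+1}(\F_q)$ on points,
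\begin{equation}\label{splitcount}
\#\{I\text{ split}:\nu(I)=\nu_0\}=m\,\frac{\qb{d+1}{r}}{\qb{d+1}{1}}\,A_{m,\chi}(r-1).
\end{equation}
The factor in front of $A_{m,\chi}(r-1)$ is at least $1$. Since $h\to\infty$ with $d$, it is enough to show that \eqref{splitcount} is within $O(q^{-h})$ of $\cLb$.

\medskip
\noindent\textbf{Step 2: The test polynomial.}
Put $B=2D\kappa h$ and $\mu=2B+12h$. Let
\[
\Theta(z)=\Pi(z)^\mu\prod_{\nu\in\mathcal N\setminus\{\nu_0\}}(z-\nu)^{h+1},
\]
and let $\Phi$ be the product of $\Theta$ and the Taylor polynomial of degree $h$ of $1/\Theta$ at $\nu_0$. Write $\Phi(z)=\sum_n\Phi_nz^n\in\Q(q)[z]$ and $\Phi^{[s]}=\Phi^{(s)}/s!$. By construction, for $\nu\in\mathcal N$ and $0\le s\le h$,
\begin{equation}\label{flat}
\Phi^{[s]}(\nu)=\begin{cases}1&\text{if $s=0$ and $\nu=\nu_0$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

Since $\Pi(\nu_0)\to D!$, the Taylor coefficients of $\Pi^{-\mu}$ at $\nu_0$ are $O(1)$. Those of $1/\Theta$ up to order $h$ are therefore $O(q^{D\kappa(h+1)})$. Hence $\Phi_n=O(q^B)$.

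Moreover, $\Phi_n=0$ unless $h\le n\le Ch$, where $C=4D^2\kappa+12D+2\kappa$ depends only on $D$. We take $d$ so large that $Ch\le\min(h_{D+1},Cd^D)$, that Lemma \ref{decay} applies, and that $c(j,C)d\ge2D\kappa+3$.

Let $I_n\subseteq\cP_D$ be the space of polynomials vanishing at $x_1,\ldots,x_n$. By Propositions \ref{propT} and \ref{propU}, the function
\[
S=\sum_n\Phi_nq^n\big(U_j(n,d)-T_j(n,d)\big)
\]
lies in $\cLb$. By \eqref{incl},
\begin{equation}\label{S}
S=\sum_s\sum_n\Phi_nq^n\binom ns\E\big[\phi_s\mathbf 1_{I_n\ne0}\big].
\end{equation}

\medskip
\noindent\textbf{Step 3: The terms with $s>h$.}
If $I_n\ne0$, then some nonzero element of $\cP_D$ vanishes at the last $n-s$ points. This event has probability at most $q^h(D/q)^{n-s}$, and it is independent of $\phi_s$. By Lemma \ref{decay}, each term of \eqref{S} with $s>h$ is $O(q^{B+h+s-cds})$. Since $B+h+s\le(2D\kappa+2)s$, this is $O(q^{-h})$.

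\medskip
\noindent\textbf{Step 4: The main term.}
For $s\le h$ we write
\[
\mathbf 1_{I_n\ne0}=\sum_{I\text{ split}}\mathbf 1_{I\subseteq I_n}+\beta(I_n).
\]
The function $\beta$ defined by this identity satisfies $|\beta|\le q^h$. It is supported on the set $\mathcal B$ of nonzero subspaces that are not split.

For split $I$, we have
\[
\E[\phi_s\mathbf 1_{I\subseteq I_n}]=\E[\phi_s\mathbf 1_{I\subseteq I_s}]\,(\nu(I)/q)^{n-s}.
\]
So the contribution of $I$ and $s$ to \eqref{S} is $q^s\,\E[\phi_s\mathbf 1_{I\subseteq I_s}]\,\Phi^{[s]}(\nu(I))$. By \eqref{flat}, these contributions add up to exactly \eqref{splitcount}.

\medskip
\noindent\textbf{Step 5: The contribution of $\beta$.}
The spaces $I_n$ form a Markov chain. From the state $I$, the chain stays in place with probability $\nu(I)/q$, and otherwise its dimension drops by one. Once it leaves $\mathcal B$ it never returns. Let $Q$ be its transition matrix restricted to $\mathcal B$, and extend functions on $\mathcal B$ by zero. The contribution of $\beta$ and $s$ to \eqref{S} is
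\begin{equation}\label{betaterm}
q^s\,\E\Big[\phi_s\cdot\big(\Phi^{[s]}(qQ)\beta\big)(I_s)\Big].
\end{equation}

We use the operator norm attached to the supremum norm. Write $qQ=Q_0+Q_1$, where $Q_0$ is diagonal with entries $\nu(I)$. Then $\|Q_0\|\le D$ and $\|Q_1\|\le q$. Because $Q_1$ lowers dimension, any product of diagonal matrices and at least $h$ copies of $Q_1$ is zero. In particular, each fixed power of $qQ$ has norm $O(q^h)$.

Since $s\le h$, we can write $\Phi^{[s]}=\Pi^{\mu-h}\Psi$. The polynomial $\Psi$ has coefficients $O(q^B)$, because $\Pi$ is monic with integer coefficients. So $\|\Psi(qQ)\|=O(q^{B+h})$.

Now expand the product of $\mu-h$ copies of $\Pi(Q_0+Q_1)$. In each nonzero term, $Q_1$ occurs fewer than $h$ times, so at least $\mu-2h$ of the copies contribute $\Pi(Q_0)$. By \eqref{small},
\[
\|\Pi(qQ)^{\mu-h}\|=O\big(q^{h-(\mu-2h)/2}\big)=O(q^{-B-4h}).
\]
Therefore \eqref{betaterm} is $O(q^h\cdot q^{B+h}\cdot q^{-B-4h}\cdot q^h)=O(q^{-h})$.

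Steps 3, 4, and 5 show that $S$ differs from \eqref{splitcount} by $O(q^{-h})$, as required.
\end{proof}

\subsection{Configurations of Lines: Details}\label{secR}

The polynomial $\chi_Z$ does not tell us which points of $Z$ are collinear. To obtain this information we introduce labelled lines in $\PP^3$, one at a time. Each is created by placing many points on a line and then removing them by interpolation.

Let $b(Z)$ be the coefficient of $t^2$ in $\chi_Z$. It equals $\sum_L(|L\cap Z|-1)$, summed over the lines $L$ spanned by $Z$.

\begin{lemma}\label{longline}
Fix $n\ge0$ and let $m$ be sufficiently large in terms of $n$. A set $Z$ of $m+n$ points has a line containing exactly $m$ of them if and only if
\[
0\le b(Z)+1-(n+1)m\le\binom n2.
\]
\end{lemma}

\begin{proof}
Put $N=m+n$. Order the points and count, for each one, the lines joining it to earlier points. The total is $b(Z)$. If a line contains exactly $a\ge2$ of the points and we list these first, we obtain
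\begin{equation}\label{bZ}
0\le b(Z)+1-a(N-a+1)\le\binom{N-a}{2}.
\end{equation}
Taking $a=m$ proves one direction.

Conversely, assume the stated inequalities, and let $a$ be the largest number of collinear points. Counting ordered pairs gives $N(N-1)\le a\,b(Z)$, so $a\ge N/(n+2)$ for large $m$. By \eqref{bZ}, $N-a$ is bounded in terms of $n$. So \eqref{bZ} gives $b(Z)=(N-a+1)N+O_n(1)$. Since also $b(Z)=(n+1)N+O_n(1)$, we have $a=m$ for large $m$.
\end{proof}

\begin{definition}
A \emph{configuration of type $(k,n)$} consists of distinct $\F_q$-lines $L_1,\ldots,L_k$ in $\PP^3$ and a set $Z\subseteq\PP^3(\F_q)$ of $n$ points lying on none of them.
\end{definition}

Let $u_1,u_2,\ldots$ be indeterminates over $\F_q$. Choose a basis $v_i,v_i'$ of $L_i$ and let $\eta_i$ be the generic point spanned by $v_i+u_iv_i'$. We will use the following property.
\begin{quote}
$(*)$ A subspace defined over $\F_q(u_l:l\ne i)$ contains $\eta_i$ only if it contains $L_i$.
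\end{quote}

We compute in the M\"obius algebra of Solomon \cite{Solomon}. It has a basis of symbols $[Y]$ indexed by the linear subspaces $Y$ of $\F_q(u_1,u_2,\ldots)^4$, and its product is $[Y][Y']=[Y+Y']$. We take coefficients in $\Z[w_1,w_2,\ldots]$, and let $\langle\,\cdot\,\rangle$ be the linear map with $\langle[Y]\rangle=t^{\dim Y}$. To a configuration we attach the element
\[
\omega=\prod_{z\in Z}(1-[z])\prod_{i=1}^k\Big(1-[L_i]-w_i\big([\eta_i]-[L_i]\big)\Big).
\]
We call $\langle\omega\rangle\in\Z[t,w_1,\ldots,w_k]$ its \emph{polynomial}. It does not depend on the chosen bases, and only finitely many polynomials occur for each type. When $k=0$ it is $\chi_Z$. The definition is motivated by the identity
\begin{equation}\label{onaline}
\prod_{y\in Y}(1-[y])=1-[L]-\sum_{y\in Y}\big([y]-[L]\big),
\end{equation}
which holds for any nonempty finite set $Y$ of points on a line $L$.

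\begin{lemma}\label{labels}
For all $k$, $n$, and $\psi$, the number of configurations of type $(k,n)$ with polynomial $\psi$ lies in $\cLb$.
\end{lemma}

\begin{proof}
We use induction on $k$. The case $k=0$ is Proposition \ref{propA}. Assume the result for $k$ and all $n$. Fix $n$ and $\psi=\psi_0+w_{k+1}\psi_1$, where $\psi_0$ and $\psi_1$ do not involve $w_{k+1}$.

For large $m$, let $S(m)$ be the number of configurations of type $(k,m+n)$ that have polynomial $\psi_0+m\psi_1$ and have a line containing exactly $m$ points of $Z$. At $w_1=\cdots=w_k=0$, the coefficient of $t^2$ in the polynomial of a configuration is $b(Z)-k$. By Lemma \ref{longline}, the polynomial decides whether such a line exists. Hence $S(m)\in\cLb$.

The line is unique when $m>n+1$. Call it $L=L_{k+1}$, and write $Z=Z'\cup Y$ with $Y=Z\cap L$. In this way we obtain a configuration $(L_1,\ldots,L_{k+1};Z')$ of type $(k+1,n)$, together with an $m$-element set $Y\subseteq L(\F_q)$ that avoids $L_1,\ldots,L_k$. Every such pair arises exactly once.

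Fix this configuration of type $(k+1,n)$, and write its polynomial as $\chi_0+w_{k+1}\chi_1$. Let $\omega'$ be the element attached to $(L_1,\ldots,L_k;Z')$. By \eqref{onaline}, the polynomial of $(L_1,\ldots,L_k;Z'\cup Y)$ is
\[
\chi_0+m\chi_1+\sum_{y\in Y}\delta(y),\qquad\text{where }\delta(y)=\big\langle\omega'\big([\eta_{k+1}]-[y]\big)\big\rangle.
\]

Expanding $\omega'$ involves at most $2^n3^k$ subspaces $H$. Each is the sum of a subset of $Z'$ and one of $0,\eta_i,L_i$ for each $i\le k$. By $(*)$, we have $\dim(H+y)=\dim(H+\eta_{k+1})$ unless $H\cap L=y$. Let $\Xi$ be the set of $\F_q$-points of the form $H\cap L$. Then $|\Xi|\le2^n3^k$, the function $\delta$ vanishes outside $\Xi$, and $\Xi$ contains every point at which $L$ meets one of $L_1,\ldots,L_k$.

It follows that the coefficients of $\chi_0+\sum_{y\in Y}\delta(y)$ are bounded in terms of $n$ and $k$. So, for large $m$, a set $Y$ is counted by $S(m)$ if and only if
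\[
Y\text{ avoids }L_1,\ldots,L_k,\qquad\chi_1=\psi_1,\qquad\chi_0+\sum_{y\in Y\cap\Xi}\delta(y)=\psi_0.
\]
These conditions depend on $Y$ only through $Y\cap\Xi$, and they do not involve $m$. Write their indicator function as $\sum_{J\subseteq Y\cap\Xi}\gamma(J)$. Then $\gamma(\emptyset)$ is $1$ if our configuration has polynomial $\psi$, and $0$ otherwise. The proportion of $m$-element subsets of $L(\F_q)$ that satisfy the conditions is
\[
\sum_{J\subseteq\Xi}\gamma(J)\binom{m}{|J|}\Big/\binom{q+1}{|J|}.
\]
This is a polynomial in $m$ of degree at most $2^n3^k$, and its value at $m=0$ is $\gamma(\emptyset)$.

Sum over all configurations of type $(k+1,n)$. We find that $S(m)/\binom{q+1}{m}$ agrees with a polynomial in $m$ of degree at most $2^n3^k$ whose constant term is the number we want. Interpolating from $2^n3^k+1$ large values of $m$ shows that this number lies in $\cLb$.
\end{proof}

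\begin{proof}[Proof of Proposition \ref{propR}]
Consider a configuration of type $(r,0)$. For $J\subseteq[r]$, put $\eta_J=\sum_{i\in J}\eta_i$. Since $[\eta_i]-[L_i]=[\eta_i](1-[L_i])$, the coefficient of the monomial $\prod_{i\in J}w_i$ in its polynomial is $(-1)^{|J|}c_J$, where
\[
c_J=\Big\langle[\eta_J]\prod_{l=1}^r(1-[L_l])\Big\rangle.
\]

Let $J=\{i,j\}$. Then $\eta_J$ is a line, and it contains no $\F_q$-point $z$. Otherwise it would equal both $z+\eta_i$ and $z+\eta_j$, and by $(*)$ it would contain both $L_j$ and $L_i$. The coefficient of $t^3$ in $c_J$ is minus the number of distinct planes among the spaces $\eta_J+L_l$.

If $L_i$ and $L_j$ are skew, they give two different planes. If they span a plane $H$, then a line $L_l\not\subseteq H$ meets $H$ in an $\F_q$-point, so it misses $\eta_J$. In this case $H$ is the only plane. Thus the polynomial decides whether the lines meet pairwise. If they do, then they are all coplanar or all concurrent.

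Now let $|J|=3$. By $(*)$, $\eta_J$ is a plane. We have $c_J=0$ if this plane contains one of the $L_l$, and $c_J=t^3-t^4$ otherwise. If all of the lines are coplanar, then $c_J=0$ for every triple. If all of the lines pass through a point $P$, then $\eta_J$ contains one of them if and only if it contains $P$. This happens if and only if the three lines indexed by $J$ are coplanar.

Consider the configurations whose lines meet pairwise and for which $c_J=0$ exactly when the triple $J$ lies in $\mathcal C$. By Lemma \ref{labels}, their number lies in $\cLb$. Since $\mathcal C$ omits a triple, each consists of lines through a unique point $P$. Projecting from $P$ shows that their number is $\#\PP^3(\F_q)$ times the count in the proposition.
\end{proof}

\section{Galois Representations in $\zeta^R_{\Z^n}(s)$}\label{sec4}

Fix an identification of $\overline\Q_\ell$ with $\mathbb C$. Let $\cK$ be the free abelian group on the irreducible representations of $\mathrm{Gal}(\overline\Q/\Q)$ that appear in some smooth projective variety. By Deligne's theorem \cite{Deligne}, each has a weight $w$: for almost all $p$, the eigenvalues of the geometric Frobenius $\mathrm{Fr}_p$ have absolute value $p^{w/2}$. Let $\LL$ denote twisting by $\overline\Q_\ell(-1)$. It raises weights by $2$, so $\cK$ is a free $\Z[\LL^{\pm1}]$-module. For an irreducible $\rho$, we can therefore speak of the \emph{$\rho$-coefficient} of an element of $\cK\otimes\Q(\LL)$. It is a rational function of $\LL$.

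For $\xi\in\cK\otimes\Q(\LL)$ and $q=p^r$ with $p$ large, let $\xi(q)$ be the trace of $\mathrm{Fr}_p^r$ on $\xi$. The class $[V]=\sum_i(-1)^i[H^i(V_{\overline\Q},\overline\Q_\ell)]$ satisfies $[V](q)=\#V(\F_q)$. By Chebotarev's theorem, $\xi$ is determined by its values at almost all primes; see \cite{Serre}.

Expanding a formula for $\Z^n$ in powers of $p^{-s}$ gives classes $\theta_{n,e}$, in the $\Q(\LL)$-span of the $[V_t]$, such that $\theta_{n,e}(p)=f_n(p^e)$ for almost all $p$. They do not depend on the formula. We need one more known fact. Subalgebra zeta functions admit a formula in terms of point counts that holds simultaneously over all finite unramified extensions of $\Z_p$, for almost all $p$ \cite[Section 3]{Rossmann}. This applies here, because unital subalgebras of $\oo^n$ correspond to arbitrary subalgebras of $\oo^{n-1}$ \cite[Proposition 2.3]{Liu}. By Chebotarev's theorem again, $\theta_{n,e}(q)=f_n(q^e)$ for these rings $\oo$.

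\begin{lemma}\label{weights}
Let $\xi\in\cK$, and suppose that $\xi(q)=O(q^a)$ as $q$ runs over the powers of all large primes. Then every irreducible representation with nonzero multiplicity in $\xi$ has weight at most $2a$.
\end{lemma}

\begin{proof}
Let $w$ be the largest weight that occurs. The part of $\xi$ of weight $w$ has nonzero trace at arbitrarily large primes $p$. For such a $p$, some eigenvalue of absolute value $p^{w/2}$ has nonzero total multiplicity. Hence $\limsup_r|\xi(p^r)|^{1/r}=p^{w/2}$, and so $w\le2a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{galois}]
Apply Theorem \ref{general}, with error $O(q^{-1})$, to a model of $X$ over $\Z$. We obtain a class
\[
\xi=[X]-\sum_ir_i(\LL)\,\theta_{n_i,e_i}
\]
with $\xi(q)=O(q^{-1})$. Choose a nonzero $u\in\Z[\LL]$ with $u\xi\in\cK$, and let $\delta=\deg u$. By Lemma \ref{weights}, only weights at most $2\delta-2$ occur in $u\xi$.

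Let $\rho$ be a composition factor of $H^*(X_{\overline\Q},\overline\Q_\ell)$. Its weight is non-negative, and it occurs in only one cohomological degree, so its multiplicity in $[X]$ is nonzero. The $\rho$-coefficient of $[X]$ is thus a nonzero Laurent polynomial of degree at least $0$. It follows that a twist of $\rho$ of weight at least $2\delta$ occurs in $u[X]$. Since this twist does not occur in $u\xi$, some $\theta_{n_i,e_i}$ has nonzero $\rho$-coefficient. Put $e=e_i$.

An irreducible factor of rank $a\ge2$ has index at least $q^{a-1}\ge q^{a/2}$. So a subring of index $q^e$ has at most $2e$ coordinates outside its factors of rank $1$. Hence $f_n(q^e)$ is a polynomial in $n$ of degree at most $2e$, and so is $\theta_{n,e}$. The $\rho$-coefficient of $\theta_{n,e}$ is a nonzero polynomial in $n$, so it is nonzero for all large $n$. For these $n$, the representation $\rho$ must appear in one of the $V_t$. There are finitely many $\rho$ to consider, and (1) follows.

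For (2), identify representations of open subgroups that agree on a smaller open subgroup. On a small enough open subgroup, an irreducible representation becomes a sum of representations that stay irreducible under further restriction. To see this, pass to the identity component of the Zariski closure of its image. These strongly irreducible classes have weights, and twisting permutes them freely. Restriction maps $\cK$ to the free abelian group that they generate.

The argument above applies unchanged when $\rho$ is one of these classes. It gives an $e$ such that the restriction of $\theta_{n,e}$ has nonzero $\rho$-coefficient for all large $n$. Now let $K$ have degree $n$. If $p$ splits completely in $K$, then $\zeta^R_{\OK,p}(s)=\zeta^R_{\Z^n,p}(s)$. By Chebotarev's theorem over the normal closure of $K$, the class attached to the coefficient of $p^{-es}$ in a formula for $\OK$ has the same restriction as $\theta_{n,e}$. So $\rho$ appears in one of the $V_t$ after restriction. Only finitely many representations are involved, so a single field $F$ suffices.
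\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Artin representations, which include those of newforms of weight $1$, appear in zero-dimensional varieties. The representations of newforms of weight at least $2$ appear in Kuga--Sato varieties \cite{Scholl}. This gives (1).

For (2), take a curve of genus $2$ whose first cohomology $\rho$ has algebraic monodromy group $\mathrm{GSp}_4$. Choose $\theta_{n,e}$ with nonzero $\rho$-coefficient. If $f_n(p^e)$ had the stated form, linear independence of characters would make a twist of $\rho$ a constituent of a tensor product of two-dimensional representations. The monodromy group of such a product has only simple factors of type $A_1$, a contradiction.

For (3), let $E$ be an elliptic curve without complex multiplication. The irreducible representation $\mathrm{Sym}^dH^1(E)$ appears in $E^d$. It has two Hodge--Tate weights that differ by $d$, so it appears in no variety of dimension less than $d$. Finally, take $\ell\ne p_0$. A quadratic character ramified at $p_0$ appears in no variety with good reduction at $p_0$.
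\end{proof}

\section{Further Questions}\label{sec5}

\subsection{Exact Formulas}

Our proof does not remove the error term from Theorem \ref{main}. The approximations are made only in Propositions \ref{propU} and \ref{propA}, and all of the other steps are exact.

\begin{question}
Is $\#X(\F_q)\in\cL$ for every scheme $X$ of finite type over $\Z$?
\end{question}

\subsection{Small Rank}

The pairs $(n_i,e_i)$ given by our argument are very large, even for simple $X$. By contrast, a cusp form of level $1$ is already present when $n=10$ \cite{Ray}.

\begin{question}
What is the smallest $n$ for which a nontrivial Artin representation, or the first cohomology of an elliptic curve, has nonzero coefficient in some $\theta_{n,e}$?
\end{question}

\end{document}
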